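\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper, textwidth=15.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Semi}{\mathsf{Semi}}
\newcommand{\Wk}{\mathsf{Wk}}
\newcommand{\fib}{\mathrm{fib}}
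\newcommand{\br}{\mathbf{r}}

\title{An equivalence between weak higher categories and iterated strictly enriched categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that all $(\infty,n)$-categories arise by iterating strict enrichment, provided that one enriches in operads. Starting from Kan complexes, we define a semistrict $(n+1)$-category as a category strictly enriched in the operad of semistrict $n$-categories. The operations of this operad are the weak functors of several variables that are strict in each variable. Categories, $2$-categories and Gray-categories are examples in dimensions one, two and three. We prove for every $n$ that semistrict $n$-categories and strict functors present the $\infty$-category of $(\infty,n)$-categories of Gepner-Haugseng.

As an application we obtain a coherence theorem of Gray type in all dimensions: every $(\infty,n)$-category is equivalent to one in which all compositions are strictly associative and unital and whiskering is strictly functorial, so that only the interchange laws remain weak.
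\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and overview}

Gepner-Haugseng \cite{GH} construct the $\infty$-category $\Cat_{(\infty,n)}$ of $(\infty,n)$-categories by applying homotopy-coherent enrichment $n$ times to spaces. Heine \cite{Heine} identifies their notion of enrichment with Lurie's, over any non-symmetric $\infty$-operad. A single step of this process can be made strict: enrichment in a good monoidal model category is equivalent to enrichment in its $\infty$-category \cite{Haugseng}. But this theorem cannot be applied twice in a row, because Bergner's model structure on simplicial categories \cite{Bergner} is not monoidal. In \cite[Section 1]{Heine} this failure is one of the reasons given for working without strict models.

The question of how much of a higher category can be made strict is older than these theories. Every bicategory is equivalent to a $2$-category, whereas strict $3$-groupoids do not model the $3$-type of the $2$-sphere \cite{Simpson98}. Gordon-Power-Street \cite{GPS} found the right statement in dimension three: every tricategory is equivalent to a Gray-category. This is a category strictly enriched in $2$-categories whose composition is a cubical functor, a certain kind of pseudofunctor of two variables that is strict in each variable. Associativity and units are strict in a Gray-category, and only the interchange law is weak.

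It has since been a basic problem to continue the sequence of sets, categories, $2$-categories and Gray-categories. One wants for every $n$ a notion that arises from the previous one by strict enrichment, in which only interchange is weak, and which captures all weak $n$-categories. The obvious approach is blocked: by Bourke-Gurski \cite{BG} no tensor product makes Gray-categories a monoidal model category.

In this article we give a solution in all dimensions by replacing tensor products with operads. For every $n$ we define an operad $\Semi_n$ of \emph{semistrict $n$-categories} and a nerve functor $\N_n$ to Segal $n$-categories. We call a map of nerves a \emph{weak functor}. The definition has three clauses:
\begin{itemize}
\item A semistrict $0$-category is a Kan complex.
\item A semistrict $(n+1)$-category is a category strictly enriched in the operad $\Semi_n$.
\item An operation $A_1,\dots,A_m\to B$ of $\Semi_n$ is a weak functor from $A_1\times\dots\times A_m$ to $B$ that is a strict functor in each variable separately.
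\end{itemize}
The unary operations of $\Semi_n$ are the strict functors. We call a strict functor a weak equivalence if its nerve is one. We prove the following theorem:

\begin{theorem}[Theorem \ref{equivalence}]\label{A}
For every $n\geq 0$ the nerve induces an equivalence
$$\Semi_n[W^{-1}]\simeq \Cat_{(\infty,n)},$$
where the left hand side is the $\infty$-category obtained from the category of semistrict $n$-categories and strict functors by inverting the weak equivalences.
\end{theorem}

Unwinding the definition gives the following corollary:

\begin{corollary}[Corollary \ref{coherence}]\label{B}
Every $(\infty,n)$-category is equivalent to one whose cells carry identities and compositions $*_0,\dots,*_{n-1}$ such that every $*_i$ is strictly associative and strictly unital, and whiskering along $*_i$ strictly preserves $*_j$ for $j>i$.
\end{corollary}

The only axiom of a strict $n$-category missing from this list is the general interchange law, and by \cite{Simpson98} it cannot be added for $n\geq 3$.

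If one takes weak functors as morphisms, the tower can even be built from cartesian monoidal categories (Corollary \ref{cartesian}).

Before we explain the proof, we say what it does not give. A weak functor is a map of coherent nerves, so its coherence data are infinite and not minimal. We do not normalize our operations as one normalizes cubical functors, and the top cells form Kan complexes instead of sets. So $\Semi_3$ contains the Gray-categories but has further objects. We also make no claim about the other proposed notions of semistrictness listed under related work.

\vspace{2mm}
In the following we explain how we prove Theorem \ref{A}. Suppose that a weak $(n+1)$-category is given as a category $\mC$ strictly enriched in Segal $n$-categories. By induction each morphism object of $\mC$ is equivalent to the nerve of a semistrict $n$-category. But a strictly associative composition cannot be transported along equivalences. Our idea is to arrange that the morphism objects are \emph{isomorphic} to nerves, so that there is nothing to transport.

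For that we introduce resolutions. A resolution of $Z$ is a trivial fibration $X\to Z$, bijective on objects, in which every lifting problem has the same large number of solutions. Any two resolutions of $Z$ are isomorphic, and the coherent nerve of a sufficiently free enriched category is a resolution. This leads to the following theorem:

\begin{theorem}[special case of Theorem \ref{strictify}]\label{C}
Every sufficiently large resolution of a fibrant Segal $n$-category is isomorphic to the nerve of a semistrict $n$-category.
\end{theorem}

To make whiskering strict we have to choose these isomorphisms compatibly with the action of the $1$-morphisms. So we prove Theorem \ref{C} for diagrams, indexed by categories that we call admissible. The induction closes because the category of whiskering contexts of a free diagram over an admissible category is again admissible (Lemma \ref{contexts}).

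\subsection{Overview}
In section \ref{nerves} we recall Segal $n$-categories and construct the coherent nerve. In section \ref{semistrict} we define semistrict $n$-categories. In section \ref{resolutions} we prove existence and uniqueness of resolutions. In section \ref{strict} we prove Theorem \ref{C} for diagrams and relative to a base. In section \ref{equiv} we deduce Theorem \ref{A} and its corollaries.

\subsection{Related work}
Crans \cite{Crans} constructs a tensor product of Gray-categories aimed at dimension four. Bourke-Lobbia \cite{BL1} avoid the obstruction of \cite{BG} by using skew monoidal structures built from weak maps, and in \cite{BL2} they treat semistrict $4$-categories as enriched categories. Their approach is the closest to ours. Notions with strict units in all dimensions are proposed by Batanin-Cisinski-Weber \cite{BCW}, Dorn \cite{Dorn} and Finster-Rice-Vicary \cite{FRV}. The strict part of the structure in Corollary \ref{B} includes that of an $n$-sesquicategory in the sense of Ara\'ujo \cite{Araujo}. We know of no earlier notion with strict units and strict associativity that has been shown to model weak $n$-categories for all $n$.

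A different kind of semistrictness weakens the units. Here Henry \cite{Henry} and Chanavat-Hadzihasanovic \cite{CH} prove strictification theorems for restricted classes of compositions. Paoli \cite{Paoli} weakens globularity instead.

Our nerve is the $2$-nerve of Lack-Paoli \cite{LP}, written with the cubes of Cordier \cite{Cordier}. Moser-Rasekh-Rovelli \cite{MRR} construct a nerve of the same kind for $(\infty,n)$-categories. The idea that a large supply of equivalent copies allows one to strictify a structure without changing its underlying object appears for monoidal categories in work of Schauenburg \cite{Schauenburg}.

\subsection{Notation and terminology}
An operad is a coloured operad in sets. Enriched categories and enriched functors are strict. An enriched functor is a local fibration (local weak equivalence, etc.) if it is one on all morphism objects. We write composition in enriched categories in diagrammatic order. The size of a multisimplicial set is the cardinality of its set of elements. A diagram has size at most $\kappa$ if all its values do.

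\section{Segal $n$-categories and the coherent nerve}\label{nerves}

In this section we fix our model of $(\infty,n)$-categories and construct the nerve that defines weak functors.

\subsection{Segal $n$-categories}

An element of an $(n+1)$-fold simplicial set has a degree $\br=(r_1,\dots,r_{n+1})$ and a total degree $|\br|=\sum r_i$. Every element is in a unique way a degeneracy of a non-degenerate one. We call $\br$ \emph{reduced} if $r_i=0$ implies $r_{i+1}=0$.

\begin{notation}
Let $\mM_n$ be the category of $(n+1)$-fold simplicial sets all of whose non-degenerate elements have reduced degree. So $\mM_0$ is the category of simplicial sets, and $\mM_{n+1}$ is the category of simplicial objects in $\mM_n$ whose $0$-th term is discrete. The category $\mM_n$ is closed under limits and colimits and is reflective in $(n+1)$-fold simplicial sets.

We call the elements of degree zero \emph{objects} and write $\Ob(X)$ for their set. We call an element \emph{constant} if it is a degeneracy of an object. For $X\in\mM_{n+1}$ we write $X(x_0,\dots,x_k)\in\mM_n$ for the fiber of the $k$-th term over a sequence of objects.
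\end{notation}

\begin{notation}
Let $\br$ be reduced. A \emph{lifting problem of degree $\br$} for a map $X\to Z$ in $\mM_n$ is a commutative square from the boundary inclusion $\partial\Delta^{\br}\subset\Delta^{\br}$ to $X\to Z$.

Attaching $\Delta^{\br}$ to an object of $\mM_n$ along $\partial\Delta^{\br}$ gives again an object of $\mM_n$, and every monomorphism in $\mM_n$ is built from such attachments. In particular the reflection $\partial h(\br)\to h(\br)$ of the boundary inclusion into $\mM_n$ is a monomorphism and not an isomorphism.
\end{notation}

\begin{notation}
Let $E$ be the right adjoint of the functor $\Ob$ on $\mM_n$, and let $I:=E(\{0,1\})$. For $X\in\mM_n$ and a map of sets $O\to\Ob(X)$ we set $X|_O:=X\times_{E(\Ob(X))}E(O)$. If $O\to\Ob(X)$ is surjective, $X|_O\to X$ has the right lifting property with respect to all monomorphisms. The same holds for $I\to *$.
\end{notation}

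We use the following two theorems.

\begin{theorem}[{Simpson \cite[Chapter 19]{Simpson12}}]\label{simpson}
There are combinatorial cartesian model structures on the categories $\mM_n$ whose cofibrations are the monomorphisms, starting with the Kan-Quillen model structure on $\mM_0$, with the following properties.
\begin{enumerate}
\item For every set $O$ the objects of $\mM_{n+1}$ with set of objects $O$ carry a Reedy model structure. Its cofibrations are the monomorphisms. Its weak equivalences are the levelwise ones, and these are weak equivalences in $\mM_{n+1}$.
\item An object $X\in\mM_{n+1}$ is fibrant if and only if it is Reedy fibrant and the Segal maps $X(x_0,\dots,x_k)\to\prod_i X(x_{i-1},x_i)$ are weak equivalences.
\end{enumerate}
\end{theorem}

We write $\mM_n^\fib$ for the full subcategory of fibrant objects. A map in $\mM_n$ is a trivial fibration if and only if all its lifting problems have solutions. By (1) a fibration $X\to Z$ in $\mM_{n+1}$ induces a Reedy fibration $X\to Z|_{\Ob(X)}$.

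Since all objects of $\mM_n$ are cofibrant, the $\mM_n$-enriched categories with set of objects $O$ form a model category whose weak equivalences and fibrations are the local ones \cite[Section 6]{SS}.

\begin{theorem}[{Haugseng \cite{Haugseng}}]\label{rune}\
\begin{enumerate}
\item The localization of $\mM_n$, and so of $\mM_n^\fib$, at the weak equivalences is $\Cat_{(\infty,n)}$.
\item Fix a set of objects $O$. The strict nerve from $\mM_n$-enriched categories to $\mM_{n+1}$ induces a fully faithful functor from the localization at the local weak equivalences to the localization at the levelwise weak equivalences. Its essential image consists of the objects whose Segal maps are weak equivalences.
\end{enumerate}
\end{theorem}

\subsection{The coherent nerve}

\begin{construction}
For $k\geq0$ let $\fC[k]$ be the $\mM_n$-enriched category with objects $0,\dots,k$ and
$$\fC[k](i,j):=E(\{S\subset\{i,\dots,j\}\mid i,j\in S\}),$$
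where composition is union. So $\fC[k](i,j)=I^{j-i-1}$ for $i<j$. Taking images of subsets makes $\fC[k]$ functorial in $[k]\in\Delta$.

Let $\mC$ be an $\mM_n$-enriched category. For $K\in\mM_n$ let $\mC^K$ be the enriched category with the same objects and morphism objects $\mC(x,y)^K$. We define $\N\mC\in\mM_{n+1}$ as follows: its objects are those of $\mC$, and a map $K\to\N\mC(x_0,\dots,x_k)$ is an enriched functor $\fC[k]\to\mC^K$ sending $i$ to $x_i$.

We have $\N\mC(x,y)=\mC(x,y)$. The functor $\N$ is accessible and preserves limits, and so has a left adjoint $\fC$. Both functors preserve the set of objects.
\end{construction}

Let $\partial I^m\subset I^m$ be the union of the faces $t_l=0$ and $t_l=1$ for $1\leq l\leq m$.

\begin{lemma}\label{matching}
Let $f:\mC\to\mD$ be an enriched functor and $k\geq1$. The relative matching map of $\N f$ at $(x_0,\dots,x_k)$ is a pullback of the map
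$$\mC(x_0,x_k)^{I^{k-1}}\to\mC(x_0,x_k)^{\partial I^{k-1}}\times_{\mD(fx_0,fx_k)^{\partial I^{k-1}}}\mD(fx_0,fx_k)^{I^{k-1}}.$$
\end{lemma}

\begin{proof}
Consider a compatible family of enriched functors on the proper faces of $[k]$. The two outer faces define it on $\fC[k](i,j)$ for $(i,j)\neq(0,k)$. The $l$-th inner face defines it on the face $t_l=0$ of $\fC[k](0,k)$, and composition at the object $l$ defines it on the face $t_l=1$. These maps agree on intersections. An extension of the family to $\fC[k]$ is precisely an extension of the resulting map from $\partial I^{k-1}$ to $I^{k-1}$.
\end{proof}

\begin{proposition}\label{nerve}\
\begin{enumerate}
\item If $\mC\to\mD$ is a local (trivial) fibration, $\N\mC\to(\N\mD)|_{\Ob(\mC)}$ is a (trivial) Reedy fibration.
\item If $\mC$ is locally fibrant, $\N\mC$ is fibrant.
\item Let $Z\in\mM_{n+1}$ be fibrant and let $\fC Z\to\mC$ be a local weak equivalence that is the identity on objects, where $\mC$ is locally fibrant. Then $Z\to\N\mC$ is a levelwise weak equivalence.
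\end{enumerate}
\end{proposition}

\begin{proof}
(1) follows from Lemma \ref{matching} since $\mM_n$ is cartesian.

(2): By (1) $\N\mC$ is Reedy fibrant. An enriched functor on $\fC[k]$ can be defined on $\fC[k](i,j)=I^m$ by induction on $j-i=m+1$. For $m\geq 1$ composition prescribes it exactly on the union $U\subset I^m$ of the faces $t_l=1$. So the Segal map is a composite of pullbacks of maps $\mC(x_i,x_j)^{I^m}\to\mC(x_i,x_j)^U$. These are trivial fibrations because $U\subset I^m$ is the $m$-fold pushout-product of the trivial cofibration $\{1\}\to I$.

(3): By (1) the adjunction $\fC\dashv\N$ is a Quillen adjunction for every fixed set of objects. The functors $\fC[k]\to[k]$ induce a natural map from the strict nerve to $\N$. It is a section of the Segal maps, and so by (2) a levelwise weak equivalence on locally fibrant categories. By Theorem \ref{rune} (2) the derived functor of $\N$ is therefore fully faithful and has $Z$ in its essential image. Hence the derived unit at $Z$ is a weak equivalence. Since $Z$ is cofibrant, the derived unit is the given map.
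\end{proof}

\section{Semistrict $n$-categories}\label{semistrict}

In this section we define the operads $\Semi_n$. A category enriched in an operad consists of objects, a colour $A(x,y)$ for any two objects, binary operations $A(x,y),A(y,z)\to A(x,z)$ and nullary operations with target $A(x,x)$, which satisfy the associativity and unit laws. An enriched functor is given by a map on objects and compatible unary operations.

\begin{definition}\label{semi}
We define by induction a category $\Semi_n$ with finite products, whose objects and morphisms we call \emph{semistrict $n$-categories} and \emph{strict functors}, together with a faithful functor $\N_n:\Semi_n\to\mM_n^\fib$ that preserves finite products.

Let $\Semi_0:=\mM_0^\fib$ and let $\N_0$ be the identity.

Given $\Semi_n$ and $\N_n$, we extend $\Semi_n$ to an operad. An operation $A_1,\dots,A_m\to B$ is a map
$$F:\N_nA_1\times\dots\times\N_nA_m\to\N_nB$$
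such that for every $i$ and all objects $a_l$ of $\N_nA_l$, $l\neq i$, the map $F(a_1,\dots,a_{i-1},-,a_{i+1},\dots,a_m)$ is the nerve of a strict functor $A_i\to B$.

Let $\Semi_{n+1}$ be the category of small categories enriched in this operad. For $A\in\Semi_{n+1}$ let $A^\flat$ be the $\mM_n$-enriched category with morphism objects $\N_n(A(x,y))$, and set $\N_{n+1}A:=\N(A^\flat)$.
\end{definition}

\begin{remark}
Operations are closed under composition. Indeed, if all variables but one are fixed at objects, a composite of operations becomes a composite of two strict functors. The unary operations are the strict functors since $\N_n$ is faithful, and the nullary operations are the objects.

Finite products in $\Semi_{n+1}$ are formed on objects and on morphism objects, and $\N_{n+1}$ preserves them. The functor $\N_{n+1}$ is faithful, and it takes fibrant values by Proposition \ref{nerve} (2).
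\end{remark}

\begin{remark}\label{unwind}
A semistrict $(n+1)$-category is the same as an $\mM_n$-enriched category together with isomorphisms of its morphism objects with nerves of semistrict $n$-categories, such that composition with any $1$-morphism on either side is a strict functor.
\end{remark}

\begin{example}
A semistrict $1$-category is a category enriched in Kan complexes. For an ordinary category $\N_1$ is the ordinary nerve, so that every $2$-category is a semistrict $2$-category. For a $2$-category $\N_2$ is the $2$-nerve of \cite{LP}, which is functorial for normal pseudofunctors. A cubical functor is a normal pseudofunctor that is strict in each variable. So every Gray-category is a semistrict $3$-category.
\end{example}

Let $A\in\Semi_n$ and $0\leq d\leq n$. A \emph{$d$-cell} of $A$ is an element of $\N_nA$ of degree $(1,\dots,1,0,\dots,0)$ with $d$ ones. Sources, targets and identities are given by faces and degeneracies. For $d\geq 1$ a $d$-cell of $A$ is a $(d-1)$-cell of some $A(x,y)$. We write $*_0$ for the composition of cells induced by the composition of $A^\flat$, and $*_{i+1}$ for the composition $*_i$ of the $A(x,y)$.

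\begin{proposition}\label{laws}
The cells of a semistrict $n$-category satisfy the following laws.
\begin{enumerate}
\item Sources and targets of composites are as in a strict $n$-category, and the identity of $a*_ib$ is the composite of the identities of $a$ and $b$.
\item Every $*_i$ is associative, and the iterated identities of $i$-cells are units for it.
\item Let $j>i$ and let $c$ be an iterated identity of an $(i+1)$-cell. Whenever the composites are defined,
$$c*_i(a*_jb)=(c*_ia)*_j(c*_ib),\qquad(a*_jb)*_ic=(a*_ic)*_j(b*_ic).$$
\end{enumerate}
Strict functors preserve all compositions.
\end{proposition}

\begin{proof}
We use induction on $n$. The last statement is immediate, and for $i>0$ the laws are laws of the morphism objects. For $i=0$ the laws (1) and (2) hold because the composition of $A^\flat$ is a strictly associative and unital map of multisimplicial sets. Law (3) holds because composition with a $1$-morphism is a strict functor.
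\end{proof}

\section{Resolutions}\label{resolutions}

In this section we introduce resolutions of diagrams and prove that they are unique up to isomorphism.

\subsection{Admissible categories}

\begin{definition}
A small category $J$ is \emph{admissible} if for every $j\in J$ the slice $J_{/j}$ is a partially ordered set in which every non-empty subset has a supremum. For morphisms $u,v$ with target $j$ we write $u\leq v$ if $u$ factors through $v$.
\end{definition}

Every morphism of an admissible category is a monomorphism. The categories $[k]$ are admissible, and so are finite products of admissible categories.

\begin{definition}
Let $J$ be admissible and $S$ a $J$-set, i.e.\ a functor from $J$ to sets. A \emph{support} of $s\in S(j)$ is a least $u\in J_{/j}$ such that $s$ lies in the image of $u$. We call $s$ a \emph{generator} if its support is $\id_j$. We call $S$ \emph{free} if $J$ acts by injective maps and every element has a support.
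\end{definition}

\begin{lemma}\label{free}
A $J$-set is free if and only if it is a coproduct of functors $J(j,-)$. In this case every element is uniquely of the form $us$ for a morphism $u$ and a generator $s$, and its support is $u$.
\end{lemma}

\begin{proof}
The functor $J(j,-)$ is free since an element $v$ has support $v$. Conversely, let $S$ be free. An element with support $u$ is of the form $us$, and $s$ is a generator by minimality of $u$. Now let $s$ be any generator and $u$ any morphism. The support of $us$ has the form $uw$, and by injectivity $s$ lies in the image of $w$. So $w$ is the identity. Thus $us$ determines $u$, and then $s$ by injectivity.
\end{proof}

\subsection{Existence and uniqueness}

We fix an infinite cardinal $\kappa$ and an admissible category $J$ with at most $\kappa$ morphisms.

If $J$ acts on a diagram $X:J\to\mM_n$ by monomorphisms, it preserves and reflects the property of being degenerate, because an element $x$ is degenerate if and only if $x=s_id_ix$ for some $i$ in some direction. For the same reason it preserves and reflects the property of being constant.

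\begin{definition}\label{resolution}
Let $Z:J\to\mM_n$ be a diagram of size at most $\kappa$ such that $J$ acts injectively on $\Ob(Z)$. A \emph{resolution} of $Z$ is a map of diagrams $X\to Z$ with the following properties:
\begin{enumerate}
\item[(R1)] It is bijective on objects, and $X$ has size at most $\kappa$.
\item[(R2)] $J$ acts on $X$ by monomorphisms, and every non-constant element has a support.
\item[(R3)] For every $j\in J$, every lifting problem of non-zero degree for $X(j)\to Z(j)$ has $\kappa$ solutions that are non-degenerate generators.
\end{enumerate}
\end{definition}

A resolution is a trivial fibration at every object of $J$.

\begin{proposition}\label{unique}
Let $Z$ be as in Definition \ref{resolution}.
\begin{enumerate}
\item There is a resolution of $Z$.
\item Any two resolutions of $Z$ are isomorphic over $Z$.
\item Let $P\to Z$ be an objectwise trivial fibration that is bijective on objects, where $P$ has size at most $\kappa$. If $X\to P$ is a resolution, then so is $X\to Z$.
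\end{enumerate}
\end{proposition}

\begin{proof}
(1): We start with the discrete diagram $\Ob(Z)$ and proceed by induction on $m\geq1$. At stage $m$ we attach $\kappa$ copies of $J(j,-)\times\Delta^{\br}$ along $J(j,-)\times\partial\Delta^{\br}$ for every $j$ and every lifting problem at $j$ of degree $\br$ with $|\br|=m$. This does not change the elements of total degree less than $m$, so that the union satisfies (R3). In every degree the non-constant elements form a coproduct of functors $J(j,-)$, which gives (R2). Condition (R1) is clear.

(2): Let $X,X'$ be resolutions. We construct compatible isomorphisms over $Z$ between their $m$-skeleta, the subdiagrams generated by the elements of total degree at most $m$. For $m=0$ both are $\Ob(Z)$.

Let $m\geq1$. By (R2) the non-degenerate elements of $X$ of any non-zero degree form a free $J$-set. By Lemma \ref{free} the $m$-skeleton of $X$ therefore arises from the $(m-1)$-skeleton by attaching one copy of $J(j,-)\times\Delta^{\br}$ for every non-degenerate generator in $X(j)$ of degree $\br$ with $|\br|=m$. The same holds for $X'$.

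We sort these generators by the lifting problem that they solve. The isomorphism of $(m-1)$-skeleta identifies the lifting problems of total degree $m$ for $X$ with those for $X'$. By (R1) and (R3) each of them is solved by exactly $\kappa$ non-degenerate generators on either side. Any choice of bijections between these sets extends the isomorphism to the $m$-skeleta.

(3): Only (R3) needs an argument. Given a lifting problem for $X\to Z$, we first solve it in $P$ and then apply (R3) for $X\to P$.
\end{proof}

\section{Turning a resolution into a semistrict $n$-category}\label{strict}

In this section we prove the strictification theorem for diagrams.

We call a cardinal $\kappa$ \emph{suitable for $n$} if $\kappa=\kappa^\lambda$ for an infinite cardinal $\lambda$ such that every $\mM_m$ with $m<n$ has a set of at most $\lambda$ generating trivial cofibrations between objects of size at most $\lambda$. There are arbitrarily large suitable cardinals. They satisfy $\kappa^{\aleph_0}=\kappa$, and a cardinal suitable for $n+1$ is suitable for $n$.

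\begin{theorem}\label{strictify}
Let $\kappa$ be suitable for $n$ and let $J$ be an admissible category with at most $\kappa$ morphisms. Let $A:J\to\Semi_n$ be a diagram and $Z\to\N_nA$ an objectwise fibration. Assume that $Z$ and $\N_nA$ have size at most $\kappa$ and that $J$ acts injectively on $\Ob(Z)$.

For every resolution $X\to Z$ there are a diagram $B:J\to\Semi_n$, a natural strict functor $B\to A$ and an isomorphism of diagrams $\N_nB\cong X$ over $\N_nA$.
\end{theorem}

Theorem \ref{C} is the case where $J$ and $A$ are terminal.

We prepare the proof by constructing a diagram of enriched categories whose nerve is a resolution and whose morphism objects also form a resolution. Until the proof of the theorem we fix a cardinal $\kappa$ suitable for $n+1$, an admissible category $J$ with at most $\kappa$ morphisms, and a diagram $\mC$ of $\mM_n$-enriched categories indexed by $J$. We assume that the sets of objects and all morphism objects of $\mC$ have size at most $\kappa$ and that $J$ acts injectively on $O:=\Ob(\mC)$.

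\subsection{A free enriched category}

\begin{construction}\label{Y}
We construct a map of diagrams of enriched categories $\mY\to\mC$ that is the identity on objects. We start with the discrete categories $O(j)$ and proceed by induction on $m\geq0$.

At stage $m$ we consider all $j\in J$, all $x,y\in O(j)$, and all lifting problems of total degree $m$ for the map to $\mC(j)(x,y)$ constructed so far. For each of them we take $\kappa$ symbols $\gamma$, which we call \emph{basic cells at $j$}. For each $\gamma$ and each $u:j\to j'$ we freely adjoin to the category at $j'$ an element $u\gamma$ of the morphism object from $ux$ to $uy$. Its boundary and its image in $\mC(j')$ are obtained by applying $u$ to the lifting problem.

Let $\mY$ be the union of all stages. We call the elements $u\gamma$ and their degeneracies \emph{letters}.
\end{construction}

An enriched category has an ordinary category of elements of each degree, and the pushouts in Construction \ref{Y} are formed degree by degree. Stage $m$ does not change the elements of total degree less than $m$. So $\mY$ has the following properties:
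\begin{enumerate}
\item[(Y1)] In every degree $\mY(j)$ is the free category on the letters. Degeneracies and morphisms of $J$ send letters to letters. The letters of each degree form a free $J$-set, in which $u\gamma$ and its degeneracies have support $u$.
\item[(Y2)] Every lifting problem for $\mY(j)(x,y)\to\mC(j)(x,y)$, including those of degree zero, is solved by $\kappa$ basic cells at $j$.
\end{enumerate}
By (Y1) the elements of the morphism objects are words in the letters. These morphism objects lie in $\mM_n$, since all letters of a word of non-reduced degree are degenerate in the same way. They have size at most $\kappa$. The category $J$ acts injectively on words, and a non-empty word lies in the image of $u$ if and only if all its letters have support $\leq u$.

\begin{lemma}\label{upper}
The map $\N\mY\to\N\mC$ is a resolution.
\end{lemma}

\begin{proof}
An element $\sigma$ of $\N\mY(j)$ of degree $(k,\br)$ consists of objects $x_0,\dots,x_k$ and compatible maps
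$$h(\br)\times\fC[k](i,i')\to\mY(j)(x_i,x_{i'}),\qquad i<i'.$$
We call the values of these maps the \emph{components} of $\sigma$. Their sources are countable, so that $\N\mY$ and $\N\mC$ have size at most $\kappa^{\aleph_0}=\kappa$. This proves (R1).

(R2): The category $J$ acts by monomorphisms on $\mY$ and so on $\N\mY$. If all components of $\sigma$ are empty words, then all $x_i$ are equal and $\sigma$ is constant.

Let $\sigma$ be non-constant. Then every $x_i$ is an endpoint of a non-empty component: otherwise $x_i$ would be equal to all the other objects, among which are the endpoints of some non-empty component. Hence $\sigma$ lies in the image of $u$ if and only if all letters of all components have support $\leq u$. The supremum of the supports of these letters is therefore a support of $\sigma$.

(R3): Consider a lifting problem of non-zero degree $(k,\br)$ at $j$. Then $k\geq1$. By Lemma \ref{matching} its solutions are the solutions of a lifting problem of $\mY(j)(x_0,x_k)\to\mC(j)(x_0,x_k)$ against the inclusion
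$$K:=\partial I^{k-1}\times h(\br)\ \cup\ I^{k-1}\times\partial h(\br)\ \subset\ L:=I^{k-1}\times h(\br).$$
We have $K\neq L$: choose an element outside the boundary in each factor of $L$ and degenerate both to a common degree.

Let $c$ be an element of $L$ outside $K$ of least total degree. It is non-degenerate and its boundary lies in $K$. By (Y2) we can send $c$ to any of $\kappa$ basic cells at $j$, and again by (Y2) each choice extends to $L$. This gives $\kappa$ different solutions. Each has a component with support $\id_j$ and so is a generator. Only finitely many solutions are degenerate, since a degenerate element is a degeneracy of one of its faces.
\end{proof}

\subsection{The category of contexts}

We call the words of degree zero, which are the $1$-morphisms of $\mY(j)$, \emph{paths}.

\begin{construction}
Let $J'$ be the following category. An object is a triple $(j,x,y)$ with $j\in J$ and $x,y\in O(j)$. A morphism $(j,x,y)\to(j',x',y')$ is a triple $(u,l,r)$, where $u:j\to j'$ is a morphism, $l$ is a path from $x'$ to $ux$, and $r$ is a path from $uy$ to $y'$. Composition is given by
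$$(u',l',r')\circ(u,l,r)=(u'u,\ l'\cdot u'(l),\ u'(r)\cdot r').$$
The morphism objects of $\mY$ form a diagram
$$H:J'\to\mM_n,\qquad H(j,x,y):=\mY(j)(x,y),$$
where $(u,l,r)$ acts by $s\mapsto l\cdot u(s)\cdot r$. Using the images of the paths in $\mC$, the morphism objects of $\mC$ also form a diagram indexed by $J'$. We set
$$Z'(j,x,y):=\mC(j)(x,y)|_{\Ob(H(j,x,y))}.$$
\end{construction}

\begin{lemma}\label{contexts}
The category $J'$ is admissible and has at most $\kappa$ morphisms.
\end{lemma}

\begin{proof}
The bound is clear. Since $J$ acts injectively on $O$, an object of the slice over $(j,x,y)$ is a triple $(u,l,r)$ such that $u\in J_{/j}$, the path $l$ starts at $x$, the path $r$ ends at $y$, and the other endpoints of $l$ and $r$ lie in the image of $u$.

By (Y1) there is at most one morphism $(u,l,r)\to(u',l',r')$ in the slice. It exists if and only if
\begin{equation}\label{order}
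u\leq u',\quad l=l'\cdot a,\quad r=b\cdot r'\quad\text{for paths $a,b$ all of whose letters have support}\leq u'.
\end{equation}
This relation is antisymmetric.

Let $(u_i,l_i,r_i)$ be a non-empty family in the slice. Let $l$ be the longest common prefix of the $l_i$ and $r$ the longest common suffix of the $r_i$, and write $l_i=l\cdot a_i$ and $r_i=b_i\cdot r$. Let $u$ be the supremum of the $u_i$ and of the supports of all letters of the $a_i$ and $b_i$.

The target of $l$ is the source of a letter of $a_i$ or, if $a_i$ is empty, the target of $l_i$. In both cases it lies in the image of $u$, and similarly for the source of $r$. So $(u,l,r)$ is an object of the slice, and by (\ref{order}) it is an upper bound of the family.

Let $(u',l',r')$ be another upper bound. Then $l'$ is a prefix of $l$ and $r'$ is a suffix of $r$. Moreover $u_i\leq u'$, and all letters of $l_i$ after $l'$ and of $r_i$ before $r'$ have support $\leq u'$. Hence $(u,l,r)\leq(u',l',r')$ by (\ref{order}).
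\end{proof}

\begin{lemma}\label{lower}
The category $J'$ acts injectively on $\Ob(Z')$, and $H\to Z'$ is a resolution of diagrams indexed by $J'$.
\end{lemma}

\begin{proof}
By (Y1) the category $J'$ acts injectively on words of every degree, and so on $\Ob(Z')=\Ob(H)$. Condition (R1) holds by construction.

(R2): By (Y1) a word is constant if and only if all its letters are. So a non-constant word has the form $s=l\cdot t\cdot r$, where $l$ and $r$ are degeneracies of paths and the non-empty word $t$ begins and ends with a non-constant letter. We identify $l$ and $r$ with these paths. Let $u$ be the supremum of the supports of the letters of $t$.

The word $s$ lies in the image of $(u',l',r')$ if and only if $l'$ is a prefix of $l$, the path $r'$ is a suffix of $r$, and all remaining letters of $s$ have support $\leq u'$. By (\ref{order}) this means $(u,l,r)\leq(u',l',r')$. So $(u,l,r)$ is a support of $s$.

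(R3): In non-zero degree the lifting problems for $H\to Z'$ are those for $\mY(j)(x,y)\to\mC(j)(x,y)$, since the boundary contains all vertices. A basic cell at $j$ of non-zero degree is non-degenerate, and by the description of supports it is a generator for $J'$. So (R3) follows from (Y2).
\end{proof}

\subsection{Proof of the strictification theorem}

\begin{proof}[Proof of Theorem \ref{strictify}]
We use induction on $n$. For $n=0$ the simplicial sets $X(j)$ are Kan complexes and we take $B=X$. We assume the theorem for $n$ and prove it for $n+1$. Let $O:=\Ob(Z)$.

\vspace{1mm}
\emph{Step 1: an enriched category over $A^\flat$.} The map $Z\to\N(A^\flat)$ is adjoint to a map $\fC Z\to A^\flat$. We apply the small object argument to it, attaching generating trivial cofibrations of $\mM_n$ to the morphism objects. This gives a factorization
$$\fC Z\to\mC\to A^\flat,$$
natural in $j\in J$. The first map is the identity on objects and a local weak equivalence, and the second map is a local fibration.

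Each step of the small object argument attaches at most $\kappa^\lambda=\kappa$ cells, and $\lambda^+\leq\kappa$ steps suffice. So the morphism objects of $\mC$ have size at most $\kappa$. Let $\mY\to\mC$ be as in Construction \ref{Y}.

\vspace{1mm}
\emph{Step 2: $X$ is isomorphic to $\N\mY$ over $\N_{n+1}A$.} Set $V:=(\N_{n+1}A)|_O$ and $U:=\N\mC$. The maps $Z\to V$ and $U\to V$ are Reedy fibrations, the second by Proposition \ref{nerve} (1). The map $Z\to U$ over $V$ is a levelwise weak equivalence by Proposition \ref{nerve} (3). We form the mapping path object
$$P:=Z\times_U(U^I\times_{V^I}V),$$
where $(-)^I$ is the levelwise cotensor with $I\in\mM_n$. It is natural in $j$, has set of objects $O$ and has size at most $\kappa$.

The two projections $P\to Z$ and $P\to U$ are maps over $V$. The first is a pullback of the trivial Reedy fibration $U^I\times_{V^I}V\to U$. The second is the composite of the Reedy fibrations $P\to Z\times_VU\to U$, and it is a weak equivalence by two-out-of-three. So both are trivial fibrations that are bijective on objects.

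We choose a resolution $X'\to P$. By Proposition \ref{unique} (3) it is also a resolution of $Z$ and of $U$. By Proposition \ref{unique} (2) and Lemma \ref{upper} we get isomorphisms $X\cong X'$ over $Z$ and $X'\cong\N\mY$ over $U$. Their composite lies over $\N_{n+1}A$.

\vspace{1mm}
\emph{Step 3: $\mY$ is semistrict.} Let $p:O\to\Ob(A)$ be the map on objects. We set
$$A'(j,x,y):=A(j)(px,py)\in\Semi_n.$$
A morphism $(u,l,r)$ of $J'$ acts on $A'$ by applying $u$ and composing with the images of $l$ and $r$. These are strict functors because $A$ is a diagram in $\Semi_{n+1}$. So $A'$ is a diagram $J'\to\Semi_n$.

The map $Z'\to\N_nA'$ is an objectwise fibration. Indeed it is the composite of $Z'(j,x,y)\to\mC(j)(x,y)$, which is a trivial fibration by (Y2) in degree zero, and of the fibration $\mC(j)(x,y)\to A^\flat(j)(px,py)$.

By Lemmas \ref{contexts} and \ref{lower} the induction hypothesis applies to $J'$, $A'$ and the resolution $H\to Z'$. We obtain a diagram $B':J'\to\Semi_n$, a natural strict functor $B'\to A'$ and an isomorphism $\N_nB'\cong H$ over $\N_nA'$.

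This identifies the morphism object $\mY(j)(x,y)$ with the nerve of $B'(j,x,y)$. Composition with a $1$-morphism of $\mY(j)$ is the action of a morphism $(\id,l,1)$ or $(\id,1,r)$ of $J'$, and so is a strict functor. By Remark \ref{unwind} we obtain a semistrict $(n+1)$-category $B(j)$ with $B(j)^\flat\cong\mY(j)$.

A morphism $u$ of $J$ acts on morphism objects by $(u,1,1)$, which is a strict functor. So $B$ is a diagram in $\Semi_{n+1}$. The map $\mY\to A^\flat$ is given on morphism objects by the nerve of $B'\to A'$, and so defines a natural strict functor $B\to A$. By Step 2 we have $\N_{n+1}B\cong\N\mY\cong X$ over $\N_{n+1}A$.
\end{proof}

\section{The equivalence}\label{equiv}

In this section we deduce our main theorem:

\begin{theorem}\label{equivalence}
For every $n\geq0$ the functor $\N_n$ induces an equivalence
$$\Semi_n[W^{-1}]\simeq\mM_n^\fib[W^{-1}]\simeq\Cat_{(\infty,n)}.$$
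\end{theorem}

The second equivalence is Theorem \ref{rune} (1). The first follows from the next two propositions.

\begin{proposition}\label{lifts}
Let $J$ be an admissible category.
\begin{enumerate}
\item For every $F:J\to\mM_n^\fib$ there are a diagram $G:J\to\Semi_n$ and a natural weak equivalence $\N_nG\to F$.
\item Let $G_1,G_2:J\to\Semi_n$ be diagrams such that there is a natural weak equivalence $\N_nG_1\to\N_nG_2$. Then $G_1$ and $G_2$ are connected by a zigzag of natural weak equivalences of diagrams in $\Semi_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with an observation. Let $A:J\to\Semi_n$ be a diagram and $P\to\N_nA$ an objectwise fibration. Choose a free $J$-set $O$ with a surjection $O\to\Ob(P)$. Then $Z:=P|_O\to P$ is an objectwise trivial fibration and $J$ acts injectively on $\Ob(Z)$. For a large enough suitable $\kappa$ we apply Theorem \ref{strictify} to a resolution of $Z$. We obtain a natural strict functor $B\to A$ whose nerve factors through an objectwise trivial fibration $\N_nB\to P$.

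For (1) we apply this to $P=F$ and the terminal diagram $A$.

For (2) we apply it to $A=G_1\times G_2$ and $P=\N_nG_1\times_{\N_nG_2}(\N_nG_2)^I$, where $(-)^I$ is the internal hom of $\mM_n$. The map $P\to\N_nG_1\times\N_nG_2=\N_nA$ is a fibration and both of its components are weak equivalences. So $G_1\leftarrow B\to G_2$ is the desired zigzag.
\end{proof}

\begin{proposition}\label{criterion}
Let $\mathcal{S}$ be a category and $T:\mathcal{S}\to\mM_n^\fib$ a functor. Call a morphism of $\mathcal{S}$ a weak equivalence if its image is one. Assume that the two statements of Proposition \ref{lifts} hold for $T$ and all admissible $J$. Then $T$ induces an equivalence on localizations.
\end{proposition}

\begin{proof}
For $k\geq0$ let $\mathcal{S}_k$ and $\mD_k$ be the categories of functors from $[k]$ to $\mathcal{S}$ and to $\mM_n^\fib$, with the natural weak equivalences as morphisms. The localization of a relative category is the completion of the simplicial space formed by these categories \cite{MG}. So it is enough to show that $T:\mathcal{S}_k\to\mD_k$ is a weak homotopy equivalence. The homotopy groups of these large categories are the colimits of those of their small subcategories.

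For a small category $K$ let $\sd K$ be the category whose objects are the functors $[m]\to K$ and whose morphisms are the injective order preserving maps over $K$. Its slices are the sets of non-empty subsets of some $[m]$. So $\sd K$ and $\sd K\times[k]$ are admissible. Evaluation at the last vertex is a natural functor $e:\sd K\to K$. It is a weak homotopy equivalence, since $\sd K$ is the barycentric subdivision of the fat realization of the nerve of $K$.

Let $\mathcal{S}'\subset\mathcal{S}_k$ and $\mD'\subset\mD_k$ be small subcategories with $T(\mathcal{S}')\subset\mD'$. We apply statement (1) to $J=\sd\mD'\times[k]$. Using two-out-of-three we obtain a functor $G:\sd\mD'\to\mathcal{S}_k$ and a natural transformation $TG\to e$ of functors to $\mD_k$. By statement (2) for $J=\sd\mathcal{S}'\times[k]$, the functors $G\circ\sd T$ and $e$ from $\sd\mathcal{S}'$ to $\mathcal{S}_k$ are connected by a zigzag of natural transformations.

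So on classifying spaces there is a map $g:|\mD'|\to|\mathcal{S}_k|$ such that $T\circ g$ and $g\circ T$ are homotopic to the inclusions of $|\mD'|$ and $|\mathcal{S}'|$. As $\mathcal{S}'$ and $\mD'$ can be taken arbitrarily large, $T$ is bijective on path components and injective on all homotopy groups.

It remains to prove surjectivity on homotopy groups. Let $x\in\mathcal{S}_k$. The component of $Tx$ in $|\mD_k|$ is the classifying space of the homotopy automorphisms of $Tx$ \cite{DK}, and so has small homotopy groups. Hence we can choose $\mathcal{S}'$ containing $x$ and $\mD'$ such that the homotopy groups of $|\mD'|$ at $Tx$ surject onto those of $|\mD_k|$. Since $T\circ g$ is homotopic to the inclusion, $T$ is surjective on the homotopy groups at $g(Tx)$. This point lies in the component of $x$.
\end{proof}

This completes the proof of Theorem \ref{equivalence}. Together with Proposition \ref{laws} it gives the following corollary:

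\begin{corollary}\label{coherence}
Every $(\infty,n)$-category is equivalent to the nerve of a semistrict $n$-category. In particular it has a model whose cells satisfy the laws (1), (2), (3) of Proposition \ref{laws} strictly.
\end{corollary}

\begin{remark}
A weak $n$-category is an $(\infty,n)$-category whose spaces of $n$-cells are homotopically discrete. All compositions are simplicial maps in the last direction, and so descend to the path components of these spaces. Thus for a weak $n$-category Corollary \ref{coherence} gives the same laws on a globular set whose top cells are the equivalence classes of $n$-cells.
\end{remark}

\begin{corollary}
Every monoidal $(\infty,n)$-category is presented by a semistrict $n$-category with a strictly associative and unital tensor product that is a strict functor in each variable.
\end{corollary}

\begin{proof}
By \cite{Haugseng} a monoidal $(\infty,n)$-category is presented by a fibrant $Z\in\mM_{n+1}$ with one object. A resolution of $Z$ has one object and is levelwise equivalent to $Z$. By Theorem \ref{strictify} a sufficiently large resolution is the nerve of a semistrict $(n+1)$-category with one object, which is a monoid in the operad $\Semi_n$.
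\end{proof}

Finally we consider the variant of Definition \ref{semi} in which all weak functors are allowed. Let $\Wk_0:=\mM_0^\fib$. Suppose that $\Wk_n$ has finite products and a fully faithful functor to $\mM_n^\fib$ that preserves them. Let $\Wk_{n+1}$ be the category whose objects are the small categories enriched in the cartesian monoidal category $\Wk_n$, and whose morphisms are all maps between their coherent nerves.

\begin{corollary}\label{cartesian}
For every $n\geq0$ the nerve induces an equivalence $\Wk_n[W^{-1}]\simeq\Cat_{(\infty,n)}$.
\end{corollary}

\begin{proof}
The functor $\N_n$ factors through $\Wk_n$, so that statement (1) of Proposition \ref{lifts} holds for $\Wk_n$. Statement (2) holds because the nerve is fully faithful on $\Wk_n$. We conclude by Proposition \ref{criterion}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Araujo} M. Ara\'ujo. Simple string diagrams and $n$-sesquicategories. \emph{Theory Appl. Categ.} 38, 2022.

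\bibitem{BCW} M. Batanin, D.-C. Cisinski and M. Weber. Multitensor lifting and strictly unital higher category theory. \emph{Theory Appl. Categ.} 28, 2013.

\bibitem{Bergner} J. E. Bergner. A model category structure on the category of simplicial categories. \emph{Trans. Amer. Math. Soc.} 359, 2007.

\bibitem{BG} J. Bourke and N. Gurski. A cocategorical obstruction to tensor products of Gray-categories. \emph{Theory Appl. Categ.} 30, 2015.

\bibitem{BL1} J. Bourke and G. Lobbia. A skew approach to enrichment for Gray-categories. \emph{Adv. Math.} 434, 2023.

\bibitem{BL2} J. Bourke and G. Lobbia. Semi-strict 4-categories as enriched categories. arXiv:2610.31448.

\bibitem{CH} C. Chanavat and A. Hadzihasanovic. Semi-strictification of $(\infty,n)$-categories. arXiv:2507.00146.

\bibitem{Cordier} J.-M. Cordier. Sur la notion de diagramme homotopiquement coh\'erent. \emph{Cahiers Topologie G\'eom. Diff\'erentielle} 23, 1982.

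\bibitem{Crans} S. Crans. A tensor product for Gray-categories. \emph{Theory Appl. Categ.} 5, 1999.

\bibitem{Dorn} C. Dorn. Associative $n$-categories. arXiv:1812.10586.

\bibitem{DK} W. G. Dwyer and D. M. Kan. A classification theorem for diagrams of simplicial sets. \emph{Topology} 23, 1984.

\bibitem{FRV} E. Finster, A. Rice and J. Vicary. A syntax for strictly associative and unital $\infty$-categories. \emph{Proceedings of LICS}, 2024.

\bibitem{GH} D. Gepner and R. Haugseng. Enriched $\infty$-categories via non-symmetric $\infty$-operads. \emph{Adv. Math.} 279, 2015.

\bibitem{GPS} R. Gordon, A. J. Power and R. Street. Coherence for tricategories. \emph{Mem. Amer. Math. Soc.} 117, 1995.

\bibitem{Haugseng} R. Haugseng. Rectification of enriched $\infty$-categories. \emph{Algebr. Geom. Topol.} 15, 2015.

\bibitem{Heine} H. Heine. An equivalence between enriched $\infty$-categories and $\infty$-categories with weak action. \emph{Adv. Math.} 417, 2023.

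\bibitem{Henry} S. Henry. Regular polygraphs and the Simpson conjecture. arXiv:1807.02627.

\bibitem{LP} S. Lack and S. Paoli. 2-nerves for bicategories. \emph{K-Theory} 38, 2008.

\bibitem{MG} A. Mazel-Gee. The universality of the Rezk nerve. \emph{Algebr. Geom. Topol.} 19, 2019.

\bibitem{MRR} L. Moser, N. Rasekh and M. Rovelli. A homotopy coherent nerve for $(\infty,n)$-categories. \emph{J. Pure Appl. Algebra} 228, 2024.

\bibitem{Paoli} S. Paoli. \emph{Simplicial methods for higher categories}. Springer, 2019.

\bibitem{Schauenburg} P. Schauenburg. Turning monoidal categories into strict ones. \emph{New York J. Math.} 7, 2001.

\bibitem{SS} S. Schwede and B. Shipley. Equivalences of monoidal model categories. \emph{Algebr. Geom. Topol.} 3, 2003.

\bibitem{Simpson98} C. Simpson. Homotopy types of strict 3-groupoids. arXiv:math/9810059.

\bibitem{Simpson12} C. Simpson. \emph{Homotopy theory of higher categories}. Cambridge University Press, 2012.

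\end{thebibliography}

\end{document}
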